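\documentclass[12pt]{article}
\usepackage[margin=72pt]{geometry}
\usepackage{amsmath,amssymb}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\fd}{\mathfrak{d}}
\newcommand{\fe}{\mathfrak{e}}
\newcommand{\ff}{\mathfrak{f}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\h}{\mathfrak{h}}
\newcommand{\fk}{\mathfrak{k}}
\newcommand{\n}{\mathfrak{n}}
\newcommand{\p}{\mathfrak{p}}
\newcommand{\q}{\mathfrak{q}}
\newcommand{\s}{\mathfrak{s}}
\newcommand{\w}{\mathfrak{w}}
\newcommand{\so}{\mathfrak{so}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\ad}{\mathrm{ad}\,}
\newcommand{\ev}{\mathrm{ev}}
\newtheorem{Proposition}{Proposition}[section]
\newtheorem{Lemma}[Proposition]{Lemma}
\newtheorem{Theorem}[Proposition]{Theorem}
\newtheorem{Corollary}[Proposition]{Corollary}
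\newtheorem{Definition}[Proposition]{Definition}
\newenvironment{Quoted}[1]{\par\medskip\noindent\textbf{#1}\par\noindent\itshape}{\par\medskip}
\newenvironment{Proof}{\par\noindent\textbf{Proof:}\quad}{\hfill$\Box$\par\medskip}
\begin{document}
\title{Killing Fields on Curvature Homogeneous Spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent
By Singer's Theorem a Riemannian manifold is locally homogeneous as soon as
its curvature and sufficiently many covariant derivatives look the same in all
points. The stabilizer filtration behind this theorem can be almost as long as
the dimension $n$. We show that on a closed manifold $C\log n$ derivatives
already force the existence of local Killing fields, where $C$ is a universal
constant. In consequence a closed manifold which is curvature homogeneous up to
this order is flat if it is Ricci flat, locally homogeneous if it is
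K\"ahler--Einstein, and locally symmetric if it is analytic and non--positively
curved.

\medskip\noindent\textbf{MSC2020:\quad 53C30;\ 53C24,\ 53C25}
\end{abstract}

\section{Introduction}\label{intro}

A basic problem about homogeneous spaces is to recognize them from their
curvature. A Riemannian manifold $M$ of dimension $n$ is called curvature
homogeneous up to order $k$, if any two of its tangent spaces are related by a
linear isometry preserving $R,\nabla R,\ldots,\nabla^kR$. This pointwise
condition does not presuppose a single local isometry. Singer \cite{sing}
considered the stabilizers $\h_i\subset\so(n)$ of $R,\ldots,\nabla^iR$ and proved
that $M$ is locally homogeneous provided the filtration
\[
 \h_0\;\supset\;\h_1\;\supset\;\ldots\;\supset\;\h_k
\]
contains an equality. According to Gromov \cite{grom} this happens after at most
$\frac32n$ steps. No sublinear bound of this kind exists, because Meusers
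\cite{meus} found homogeneous spaces whose filtration decreases strictly for
$n-4$ steps. Weingart \cite{wein} made the filtration the basis of a moduli and
deformation theory of homogeneous spaces. He observed that its successive
quotients carry commuting directional derivatives, and that the associated
Spencer cohomology restricts the deformations which fix a given number of
derivatives of the curvature.

Much less is known as long as the filtration has not become stationary. There
are closed inhomogeneous manifolds which are curvature homogeneous of order zero
\cite{fkm}. Rigidity has been proved in small dimensions, for example for
Einstein $4$--manifolds \cite{derd}, and for special curvature tensors, like those
of irreducible symmetric spaces \cite{tv}; curvature tensors with certain very
large stabilizers are studied in \cite{tsuk}. Our main result makes no assumption
on the algebraic type of the curvature. It says that symmetry appears
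exponentially earlier than the filtration is guaranteed to stop:

\begin{Quoted}{Theorem \ref{main} (Existence of Killing Fields)}
There is a universal constant $C$ with the following property. Let $M$ be a
complete Riemannian manifold of dimension $n\geq2$ on which each $\nabla^iR$ is
bounded, for example a closed manifold. If $M$ is curvature homogeneous up to
order $k\geq C\log n$, then $M$ has non--zero local Killing fields near every point
of a dense open subset. If moreover $M$ is analytic, then the isometry group of
its universal cover has positive dimension.
\end{Quoted}

Closed Einstein or non--positively curved manifolds typically have no local
Killing fields at all, and under many geometric assumptions a single one has
strong consequences. In this way we obtain a logarithmic version of Singer's
Theorem:

\begin{Quoted}{Theorem \ref{rigid} (Rigidity of Closed Manifolds)}
Let $M$ be a closed Riemannian manifold of dimension $n\geq2$, which is curvature
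homogeneous up to order $k\geq C\log n$.
\begin{enumerate}
\item If $M$ is Ricci flat, then it is flat.
\item If $M$ is K\"ahler--Einstein, then it is locally homogeneous. For
 non--positive scalar curvature it is locally symmetric.
\item If $M$ is analytic and has non--positive sectional curvature, then it is
 locally symmetric.
\item If $M$ is analytic and aspherical with word hyperbolic fundamental group,
 then it is locally symmetric.
\item Let $M$ be analytic and simply connected. If $\chi(M)\neq0$, or $M$ is
 K\"ahler, or $M$ has even dimension and positive sectional curvature, then $M$
 is homogeneous.
\end{enumerate}
\end{Quoted}

For locally homogeneous $M$ the first and third statements are classical, see
Alekseevskii--Kimel'fel'd \cite{ak} and Heintze \cite{hein}, Azencott--Wilson
\cite{aw}. To our knowledge the statements of Theorem \ref{rigid} were available
in general dimension only through Singer's Theorem, and thus for $k$ linear in
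$n$. We do not know whether $C\log n$ can be replaced by a constant, and the
corresponding questions for $k=0$ are not settled here. Analyticity is
automatic for Einstein metrics. It serves only to integrate infinitesimal
symmetries to global Killing fields.

The proof does not try to shorten the filtration. Because $\dim\h_0<n^2$, a
filtration of length $C\log n$ contains a long stretch on which the dimension
drops only by a small percentage. On this stretch either an ideal survives
unchanged, or a classical Lie algebra shrinks through standard blocks, as in
Meusers' examples. In the second case we use the commutativity of the
directional derivatives to show that the directions moved by a block lie in an
honest Lie algebra. This Lie algebra acts on the remaining data by preserving a
compact orbit, and the kernel of this action consists of infinitesimal
symmetries. The framework is due to Kostant \cite{kost}, Nomizu \cite{nomi} and
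Singer, see also Console--Olmos \cite{co}. The skew algebra, the derived
subalgebras and the directional derivatives are taken from \cite{wein}, where
the recursive description of the filtration is attributed to joint work with
Meusers.

Section \ref{filt} recalls this framework. In Section \ref{crit} we prove a
criterion for the existence of Killing fields, which does not require the
filtration to be stationary. Section \ref{blocks} locates the blocks, and Section
\ref{deriv} verifies the criterion and completes the proof of Theorem
\ref{main}. The applications to closed manifolds are derived in Section
\ref{closed}. All manifolds are connected.

\section{Killing Generators and the Stabilizer Filtration}\label{filt}

Let $V=\R^n$ be euclidean space, and let $\star$ denote the action of $\so\,V$ on
tensors. The Levi--Civita connection form and the canonical form identify every
tangent space of the orthonormal frame bundle of $M$ with $\so\,V\oplus V$. Every
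$y=X\oplus x$ in this space thus defines a constant vector field on the frame
bundle, which is complete if $M$ is. We consider a tensor field $S$ as an
equivariant function on the frame bundle, so that
\begin{equation}\label{der}
 y\,S\;=\;\nabla_xS\,-\,X\star S .
\end{equation}
In a frame with curvature $R$ the bracket of two constant vector fields is
\begin{equation}\label{bra}
 [\,X\oplus x,\;X'\oplus x'\,]\;=\;
 \big(\,[X,X']-R_{x,x'}\,\big)\,\oplus\,\big(\,Xx'-X'x\,\big).
\end{equation}

\begin{Definition}[Killing Generators]
A Killing generator in a frame $u$ is an element $y\in\so\,V\oplus V$ such that
$y\,\nabla^iR$ vanishes in $u$ for all $i\geq0$.
\end{Definition}

The value $\ev_u\xi$ in $u$ of the natural lift of a Killing field $\xi$ is a
Killing generator. Conversely Nomizu \cite{nomi} proved that over a dense open
subset of $M$ all Killing generators come from local Killing fields, and that on
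a simply connected analytic manifold $\ev_u$ is a bijection from the global
Killing fields to the Killing generators in $u$.

From now on $M$ is curvature homogeneous up to order $k$. Fix a frame and let
$R^0=R,R^1,\ldots,R^k$ be the values of the covariant derivatives of the
curvature in it. For $i\leq k$ the frames in which the derivatives up to order $i$
take these values form a principal bundle $P_i$ over $M$. Its structure group is
compact with Lie algebra $\h_i$. We endow $\so\,V\oplus V$ with the skew bracket
(\ref{bra}) for the fixed $R$, on which $\h_0$ acts by derivations. For $i<k$ the
tangent space of $P_i$ in every point of $P_k$ is
\[
 \g_i\;:=\;\{\;X\oplus x\;|\;R^{p+1}(x,\ldots)=X\star R^p
 \textrm{ for all }p\leq i\;\}.
\]
This space projects onto $V$ with kernel $\h_i$. Hence we may choose a linear
map $A:V\to\so\,V$, the connection, such that
\[
 \g_i\;=\;\hat V+\h_i\quad\textrm{for all }i<k,
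 \qquad\textrm{where}\quad\hat x\;:=\;A_x\oplus x .
\]

\begin{Lemma}[Brackets in the Stabilizer Filtration]\label{brackets}
The Jacobi identity holds for any three elements of $\g_0$. Moreover
$[\g_i,\g_i]\subset\g_{i-1}$ for $0<i<k$, and for $0\leq i<k$
\[
 \h_{i+1}\;=\;\{\;X\in\h_i\;|\;[X,\g_i]\subset\g_i\;\}.
\]
\end{Lemma}

\begin{Proof}
We calculate in a point of $P_k$. The Jacobi identity for constant vector fields
differs from that for (\ref{bra}) by derivatives of $R$ in their directions, which
vanish on $\g_0$. For $y,z\in\g_i$ and $p<i$ equation (\ref{der}) shows that
$z\,y\,\nabla^pR$ and $y\,z\,\nabla^pR$ vanish, so $[y,z]\in\g_{i-1}$. Finally
$[X,\hat x]\,\nabla^pR=-(X\star R^{p+1})(x,\ldots)$ for $X\in\h_i$ and $p\leq i$.
\end{Proof}

In particular $[\hat V,\hat V]\subset\g_{k-2}$. For $X\in\so\,V$ we have
\begin{equation}\label{dd}
 [X,\hat x]\;=\;\widehat{Xx}\,+\,\partial_xX,
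 \qquad\qquad
 \partial_xX\;:=\;(X\star A)_x\;=\;[X,A_x]-A_{Xx},
\end{equation}
so that $\h_{i+1}$ is the stabilizer in $\h_i$ of the class of $A$ in
$V^*\otimes(\so\,V/\h_i)$. The following properties of the quotients
$\h^i:=\h_{i-1}/\h_i$ are essentially the comodule structure of \cite{wein}.

\begin{Lemma}[Directional Derivatives]\label{comod}
For $0<i\leq k-2$ formula (\ref{dd}) induces linear maps
$\partial_x:\h^{i+1}\to\h^i$, $x\in V$, without common kernel. The map
$V\otimes\h^{i+1}\to\h^i$ is $\h_{i+1}$--equivariant, and
$\partial_x\partial_v=\partial_v\partial_x$ wherever these compositions are defined.
\end{Lemma}

\begin{Proof}
The first statement follows from Lemma \ref{brackets}. For $X\in\h_i$ and
$Y\in\h_{i+1}$ the last term in $Y\star(X\star A)=[Y,X]\star A+X\star(Y\star A)$
lies in $V^*\otimes\h_i$, which gives equivariance. Modulo $\g_{i-1}$ we have
$[[X,\hat x],\hat v]\equiv\partial_v\partial_xX$ and $[X,[\hat x,\hat v]]\equiv0$,
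so commutativity follows from the Jacobi identity.
\end{Proof}

\section{A Criterion for the Existence of Killing Fields}\label{crit}

Call a subalgebra $\fa$ with $\h_{k-3}\subset\fa\subset\h_0$ admissible, if it is
the Lie algebra of a compact subgroup of $\mathbf{O}(V)$. Put $\fa_0:=\fa$ and let
$\fa_{i+1}$ be the stabilizer in $\fa_i$ of the class of $A$ in
$V^*\otimes(\so\,V/\fa_i)$. This construction preserves inclusions, so that
$\h_p\subset\fa$ implies $\h_{p+1}\subset\fa_1$ and $\h_{p+2}\subset\fa_2$. For
$i=0,1,2$ we set $\q_i:=\hat V+\fa_i$ and note that $[\hat V,\hat V]\subset\q_1$
and $\g_{k-1}\subset\q_2$.

Let $\fd_0$ be the largest $\fa$--invariant subspace of $\q_0$. It has the form
$\hat D+\fa$ for a subspace $D\subset V$. The subspace $[\fd_0,\fd_0]$ is
$\fa$--invariant and contained in $[\hat V,\hat V]+\fd_0\subset\q_0$, hence
$\fd_0$ is a Lie algebra. For $i=0,1$ define recursively the Lie subalgebras
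\[
 \fd_{i+1}\;:=\;\{\;y\in\fd_i\;|\;[y,\q_i]\subset\q_i\;\}\;=\;\hat D+\fa_{i+1}.
\]
The second equality holds because
$[\hat D,\q_i]\subset[\hat V,\hat V]+\fd_i\subset\q_i$. The Lie algebra $\fd_1$
and the compact connected group $G_1\subset\mathbf{O}(V)$ with Lie algebra
$\fa_1$ act on
\[
 Q\;:=\;\q_0/\fd_0\;=\;V/D
 \qquad\textrm{and on}\qquad
 \Hom(\,Q,\;\q_0/\fd_1\,).
\]
The latter space contains the element $\Phi:x+D\mapsto\hat x+\fd_1$. We denote by
$\E$ the linear span of the compact orbit $G_1\Phi$.

\begin{Lemma}[Invariance of the Compact Orbit]\label{orbit}
The subalgebra $\fd_2$ annihilates $\Phi$. The flows of all elements of $\fd_1$
preserve $G_1\Phi$, and $\E$ carries a $\fd_1$--invariant scalar product.
\end{Lemma}

\begin{Proof}
The map $\Phi$ is the section of $\q_0/\fd_1\to Q$ with image $\q_1/\fd_1$, and this
image is $\fd_2$--invariant. Hence $\fd_2$ annihilates $\Phi$. Since
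$\fd_1=\fa_1+\fd_2$, the linear vector fields defined by $\fd_1$ are tangent to
$G_1\Phi$ in $\Phi$. As $\fd_1$ is $G_1$--invariant, they are tangent to this orbit
everywhere. The group generated by their flows therefore preserves a compact
set spanning $\E$, and so it is a bounded subgroup of $\mathbf{GL}(\E)$.
\end{Proof}

\begin{Definition}[Kernel of an Admissible Subalgebra]
The kernel $\n=\n(\fa)$ of an admissible subalgebra $\fa$ is the ideal of all
elements of $\fd_1$ acting trivially on both $Q$ and $\E$.
\end{Definition}

An element of $\n$ acts trivially on $Q$ and annihilates $\Phi$, so it
annihilates the image of $\Phi$. In other words $[\q_1,\n]\subset\fd_1$, in
particular $\n\subset\fd_2$. Consider the ideals $\n^{(0)}:=\fd_1$, $\n^{(1)}:=\n$
and $\n^{(p+1)}:=[\n,\n^{(p)}]$ for $p\geq1$. The Jacobi identity gives
$[\q_1,\n^{(p+1)}]\subset\n^{(p)}$ by induction. For the limit $\ff$ of this
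descending sequence of $G_1$--invariant ideals we conclude
\begin{equation}\label{ideal}
 [\,\q_1,\,\ff\,]\;\subset\;\ff .
\end{equation}
If $\ff=0$, then $\ad y$ is nilpotent on $\q_1$ for every $y\in\n$.

Suppose now that $M$ is simply connected. A component $P^\circ$ of $P_k$ is then a
principal bundle whose structure group is connected and contained in $G_1$. Let
$P:=P^\circ G_1\subset P_0$ be its extension to a principal $G_1$--bundle. Its
tangent space in the points of $P^\circ$ is $\q_1$.

\begin{Proposition}[Killing Generators in the Kernel]\label{killing}
All elements of $\ff$ are Killing generators in all frames of $P$. If $\ff=0$, if
$M$ is complete and if each $\nabla^iR$ is bounded, then all elements of $\n$ are
Killing generators in all frames of $P$.
\end{Proposition}

\begin{Proof}
For $u\in P$ and $x\in V$ let $e_x(u)=\sigma_u(x)\oplus x$ be the unique vector over
$x$ tangent to $P$ with $\sigma_u(x)\perp\fa_1$. The function
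$\sigma:P\to V^*\otimes\fa_1^\perp$ is $G_1$--equivariant. On $P^\circ$ it is
constant and equal to the class of $A$, whose stabilizer is $\fa_2$. In a point
$u\in P^\circ$ its differential thus vanishes on $T_uP^\circ+\fa_2=\q_2\supset\n$.
Since $\n$ is $G_1$--invariant, every constant vector field $y\in\n$ is tangent to
all of $P$ and satisfies $y\,\sigma=0$ there. In consequence the iterated brackets
$(\ad y)^pe_x$ of vector fields on $P$ can be calculated pointwise by (\ref{bra}).

In both cases we show by induction on $i$ that the vector fields in question
annihilate $S=\nabla^iR$ along $P$. For $i=0$ this function is constant on $P$. For
the inductive step we use
\[
 \nabla_xS\;=\;e_xS\,+\,\sigma(x)\star S .
\]
If $y\in\ff$, then $[y,e_x]$ takes its values in $\ff$ by (\ref{ideal}) and
equivariance. Hence $y\,\nabla_xS=[y,e_x]\,S=0$. If $\ff=0$ and $y\in\n$, then
$(\ad y)^pe_x=0$ on $P$ for large $p$, and so
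\[
 y^p\,\nabla_xS\;=\;\big((\ad y)^pe_x\big)\,S\;=\;0 .
\]
Thus $\nabla_xS$ is a polynomial along every flow line of $y$. These flow lines
are complete and $\nabla S$ is bounded, so the polynomial is constant.
\end{Proof}

\section{Large Blocks in the Stabilizer Filtration}\label{blocks}

It remains to find an admissible subalgebra with non--zero kernel, which is a
purely algebraic problem. For a hermitian vector space $W$ over
$\F=\R,\mathbb{C}$ or $\mathbb{H}$ let $\s(W)$ be the Lie algebra $\so(W)$,
$\mathfrak{su}(W)$ or $\mathfrak{sp}(W)$. Dimensions of such spaces are taken
over $\F$. A subalgebra $\s(W')\subset\s(W)$ with $W'\subset W$ is called a block.
A real representation of $\s(W)$ is called small, if it is a sum of trivial
representations and copies of $W$. For a representation $N$ of a compact Lie
algebra $\s$ we write $N=N^\s\oplus\s N$ for the splitting into fixed vectors and
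non--trivial constituents.

\begin{Lemma}[Subalgebras Containing a Block]\label{block}
Let $\s(W)$ be an ideal of a compact Lie algebra $\h$ and $\s'=\s(W')$ a block
with $\dim W'\geq5$. Then $\h/\s'$ is a small representation of $\s'$. In every
subalgebra $\fb$ with $\s'\subset\fb\subset\h$ the ideal generated by $\s'$ is a
block of $\s(W)$.
\end{Lemma}

\begin{Proof}
We have $[\s',\h]=\s'\oplus\Hom_\F(W'^\perp,W')$. By Schur's Lemma
$[\s',\fb]=\s'\oplus\Hom_\F(U,W')$ for an $\F$--subspace $U\subset W'^\perp$. This
subspace generates $\s(W'\oplus U)$, and it is invariant under its complement
$\fb^{\s'}$ in $\fb$.
\end{Proof}

We need three standard facts about the classical Lie algebras. Let $T$ be a
maximal torus of the group of a block $\s(W')$ with $\dim W'\geq10$. The weights
of $T$ on the complexification of a small representation of $\s(W)$ are among
$0,\pm\epsilon_1,\pm\epsilon_2,\ldots$. All other weights will be called large.
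\begin{itemize}
\item[(F1)] Every non--trivial irreducible constituent of $W\otimes_\R W$ has a
 large weight. Indeed, after complexification these constituents are exterior
 or symmetric squares of the defining representation or its dual, their trace
 free parts, or the adjoint representation. Each has one of the weights
 $\pm\epsilon_1\pm\epsilon_2$.
\item[(F2)] For $\dim W\geq10$ the fifth real tensor power of $W$ contains no
 invariants of $\s(W)$, by the First Fundamental Theorem of invariant theory.
\item[(F3)] If $\dim W$ is sufficiently large, then every subalgebra of $\s(W)$ of
 dimension at least $\frac{99}{100}\dim\s(W)$ contains a block $\s(W')$ with
 $\dim W'\geq\frac12\dim W$.
\end{itemize}
Sharper forms of (F3) can be found in \cite{hh}. It follows from Dynkin's
classification \cite{dynk}, by which a proper subalgebra acting irreducibly over
$\F$ has at most two thirds of the full dimension once $\dim W$ is large. In fact
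the largest irreducible summand $W'$ under a subalgebra as in (F3) has
$\dim W'\geq\frac9{10}\dim W$ by counting dimensions. The subalgebra then
projects onto $\s(W')$, and the corresponding simple ideal is too large to act
non--trivially on $W'^\perp$.

\begin{Lemma}[Slow Stretches of the Filtration]\label{slow}
There is a universal constant $C$ such that for $k\geq C\log n$ we can find
$r\geq0$ with $r+240\leq k-3$ satisfying one of the following conditions:
\begin{itemize}
\item[(a)] $\h_r=0$.
\item[(b)] $\h_{r+3}$ contains a non--zero ideal of $\h_r$.
\item[(c)] $\h_r$ has a simple ideal $\s(W_r)\not\subset\h_{r+3}$ with a block
 $\s(W')\subset\h_{r+240}$, where $\dim W'\geq10$.
\end{itemize}
\end{Lemma}

\begin{Proof}
Let $\varepsilon>0$ be a small universal constant. As $\dim\h_0<n^2$, the
dimension can drop by a factor $1-\varepsilon$ at most
$1+2\varepsilon^{-1}\log n$ times before it vanishes. For suitable $C$ we thus
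find $r$ with $r+240\leq k-3$ such that $\fb:=\h_{r+240}$ has codimension at most
$\varepsilon d$ in $\h_r$, where $d:=\dim\h_r$.

Assume that (a) and (b) fail. The center of $\fb$ acts faithfully on $\h_r/\fb$,
because the kernel of this action is central in $\h_r$. It therefore has
dimension at most $\varepsilon d$, so that $\dim[\fb,\fb]\geq(1-2\varepsilon)d$. A
simple ideal of $\fb$ either lies in a simple ideal $\s$ of $\h_r$ or projects
injectively to at least two of them. Summing over all $\s$ we obtain
\[
 2\dim[\fb,\fb]\;\leq\;\sum_\s\big(\dim\s+\dim(\s\cap\fb)\big).
\]
Hence some $\s$ satisfies $\dim(\s\cap\fb)\geq(1-4\varepsilon)\dim\s$. Since (b)
fails, $\s\not\subset\h_{r+3}$, which forces $\dim\s\geq1/(4\varepsilon)$. For
small $\varepsilon$ the ideal $\s$ is thus classical, and (F3) implies (c).
\end{Proof}

\begin{Lemma}[Surviving Ideals]\label{easy}
In the cases (a) and (b) there is an admissible subalgebra with non--zero kernel.
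\end{Lemma}

\begin{Proof}
In case (a) we take $\fa=0$ and find $Q=0$ and $\n=\hat V$. In case (b) let
$\fk\subset\h_{r+3}$ be the ideal and take $\fa=\h_{r+2}$, so that
$\fa_1=\h_{r+3}$. As $\fk$ acts trivially on $\h^{r+3}$ and $\h^{r+2}$,
equivariance in Lemma \ref{comod} gives $\partial_x\fa\subset\fa$ for all
$x\in\fk V$. The subspace $\fk V$ is $\fa$--invariant, so $\fk V\subset D$ by
(\ref{dd}). Thus $\fk$ acts trivially on $Q$ and on $\fd_0/\fd_1=\h^{r+3}$. By
complete reducibility it acts trivially on $\q_0/\fd_1$, and so $\fk\subset\n$.
\end{Proof}

\section{Directional Derivatives along a Block}\label{deriv}

In this section we treat case (c) of Lemma \ref{slow}. Put $j:=r+237$. For
$r\leq i\leq j+3$ the ideal of $\h_i$ generated by $\s(W')$ is a block
$\s_i=\s(W_i)$ by Lemma \ref{block}, and $\h_r/\s_i$ is a small representation of
$\s_i$. Weights always refer to a fixed maximal torus $T$ of the group of
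$\s_{j+3}$, and weight vectors are taken in the complexification.

\begin{Lemma}[Fixed Directions Suffice]\label{fixed}
Let $r+230\leq i\leq j$. An element $Y\in\h^i$ with $\partial_tY=0$ for all
$t\in V^{\s_i}$ vanishes.
\end{Lemma}

\begin{Proof}
The spaces $\h^i,\h^{i-1},\ldots,\h^{r+1}$ are small representations of $\s_i$,
and the directional derivatives between them are equivariant. Let $J\in\s_i$
satisfy $J^3=-J$ on $W_i$, so that its eigenvalues on these spaces are among
$0,\pm\sqrt{-1}$. If $Jx=\sqrt{-1}\,\lambda x$, then $\partial_x$ shifts
eigenvalues by $\sqrt{-1}\,\lambda$ and vanishes unless $\lambda$ is an integer.
A product of three such operators with non--zero $\lambda$ of the same sign
vanishes. By commutativity every product of five derivatives in directions of
$JV$ vanishes.

The Lie algebra $\s_i$ is generated by at most $57$ such elements $J$. To see
this choose an orthonormal basis of $W_i$ and take
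\[
 e_1\wedge e_2+e_3\wedge e_4+\ldots,\qquad\qquad
 e_2\wedge e_3+e_4\wedge e_5+\ldots,
\]
together with at most $55$ conjugates of $e_1\wedge e_2$ spanning the simple Lie
algebra $\s(\F^5)$. By Lemma \ref{block} the subalgebra they generate has a block
$\s(W'')$ with $W''\supset\F^5$ as an ideal. The subspace $W''$ is invariant under
the two displayed elements and hence equals $W_i$.

It follows that $\s_iV$ is the sum of at most $57$ subspaces $JV$. So every product
of $229=4\cdot57+1$ derivatives in directions of $\s_iV$ vanishes on $\h^i$. By
assumption and commutativity all $229$--fold derivatives of $Y$ vanish, and
Lemma \ref{comod} gives $Y=0$.
\end{Proof}

\begin{Lemma}[Directions of Large Weight]\label{large}
If $x\in V\otimes\mathbb{C}$ has a large weight $\mu$, then $\partial_x$ vanishes on
$\h^j\otimes\mathbb{C}$.
\end{Lemma}

\begin{Proof}
Let $\mathcal{T}$ be the space of symmetric bilinear maps
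$\eta:V\times V\to\h^{j-2}$ for which $\partial_{v''}\eta(v,v')$ is symmetric in
all three arguments. By Lemma \ref{comod} this is a representation of
$\h_{j-2}$. Let $t,t'$ range over the vectors fixed by $\s_{j-2}$. If all
$\eta(t,t')$ vanish, then $\partial_{t'}\eta(v,t)=\partial_v\eta(t',t)=0$, so
$\eta(v,t)=0$ by Lemma \ref{fixed}. The same argument once more gives $\eta=0$.
Hence $\mathcal{T}$ embeds $T$--equivariantly in a sum of copies of $\h^{j-2}$
and has no large weights.

Let $Y\in\h^j\otimes\mathbb{C}$ have weight $\alpha$. Then
$\eta(v,v'):=\partial_{v'}\partial_vY$ is an element of
$\mathcal{T}\otimes\mathbb{C}$ of weight $\alpha$. Let $\sigma$ be the class of $A$
in the euclidean representation $V^*\otimes(\so\,V/\h_{j-2})$ of $\h_{j-2}$. For
every $v$ we have $\eta(v,\cdot)=X_v\star\sigma$, where
$X_v\in\h_{j-2}\otimes\mathbb{C}$ represents $\partial_vY$. Choose $X:=X_x$ of
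weight $\alpha+\mu$. The element $\bar X\star\eta$ has the large weight $-\mu$ and
thus vanishes. Inserting $x$ we find
\[
 \bar X\star(X\star\sigma)\;=\;\eta(\bar Xx,\cdot)\;=\;X_{\bar Xx}\star\sigma .
\]
The right hand side is orthogonal to $\sigma$, whereas the scalar product of the
left hand side with $\sigma$ is $-|X\star\sigma|^2$. So $X$ stabilizes $\sigma$ and
lies in $\h_{j-1}\otimes\mathbb{C}$, which means $\partial_xY=0$.
\end{Proof}

We abbreviate $\s:=\s_j$ and $E:=\s V$. Let $\fc$ be the centralizer of $\s$ in
$\h_{j-1}$ and put $\fb:=\s\oplus\fc$, so that $\h_j\subset\fb\subset\h_{j-1}$.

\begin{Corollary}[Derivatives of the Block]\label{key}
For all $x\in E$ we have $\partial_x\s\subset\fb$.
\end{Corollary}

\begin{Proof}
The directional derivatives induce an $\s$--equivariant map
$E\to\Hom(\s\h^j,\s\h^{j-1})$. Its image is a sum of non--trivial constituents of
$W_j\otimes_\R W_j$ and has no large weights by Lemma \ref{large}. By (F1) it is
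zero. Thus $\partial_x$ maps $\s\h^j$ to vectors fixed by $\s$ for all $x\in E$.

Let $X\in\s$ and $t\in V^\s$. The class $\partial_tX\in\h^j$ is represented by
$[X,A_t]$ and hence lies in $\s\h^j$. Therefore
$\partial_t\partial_xX=\partial_x\partial_tX$ is fixed by $\s$. As $\partial_t$
commutes with $\s$, the component of $\partial_xX\in\h^j$ in $\s\h^j$ is
annihilated by all these $\partial_t$ and vanishes by Lemma \ref{fixed}. So
$\partial_xX\in\fc+\h_j=\fb$.
\end{Proof}

We cannot conclude that these derivatives preserve $\h_j$ itself. This is the
reason for allowing admissible subalgebras which are not members of the
stabilizer filtration.

\begin{Proposition}[Construction of an Admissible Subalgebra]\label{constr}
There is an admissible subalgebra $\fa$ with
$\s+\h_{j+1}\subset\fa\subset\fb$ for which $D$ contains $E$.
\end{Proposition}

\begin{Proof}
By (\ref{dd}) and Corollary \ref{key} the subspace $\p:=\hat E+\fb$ is
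$\s$--invariant. Its fixed vectors are $\fc$, so that $\p=\w\oplus\fc$ with
$\w:=[\s,\p]$. The subspace $\w$ projects onto $E$ with kernel $\s$. We define
\[
 \fa\;:=\;\{\;X\in\fb\;|\;[X,\w]\subset\w\;\},
 \qquad\qquad
 \fe\;:=\;\hat E+\s+\h_{j+1}\;\subset\;\p .
\]
Evidently $\fa$ belongs to a compact group and contains $\s$. It suffices to
prove that the $\fc$--component of every element of $\fe$ lies in $\fa$. In this
case $\h_{j+1}\subset\fa$, so $\fa$ is admissible. Moreover $\hat E+\fa=\w+\fa$ is
$\fa$--invariant, which means $E\subset D$.

All brackets of elements of $\p\subset\g_{j-1}$ lie in the $\s$--invariant space
$\g_{j-2}$. Consider
\[
 \pi:\;\g_{j-2}\;\longrightarrow\;\U\;:=\;\g_{j-2}\big/\big(\w+\g_{j-2}^\s\big).
\]
Since $V/E$ is trivial and $\h_{j-2}/\s$ is small, $\U$ is a sum of copies of
$W_j$. We make two observations about $\fe$, which is $T$--invariant because
$\s_{j+3}\subset\h_{j+2}$. First, $T$ acts trivially on $\p/\fe$, so all vectors of
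non--zero weight in $\w$ lie in $\fe$. Second, $[\fe,\fe]\subset\hat V+\fb$ by
Lemma \ref{brackets} and Corollary \ref{key}, and $T$ acts trivially on
$(\hat V+\fb)/\w$. Hence
\begin{equation}\label{zero}
 \pi[\,\fe,\fe\,]\quad\textrm{consists of vectors of weight zero.}
\end{equation}
Let $\w_1$ be the sum of all copies of $W_j$ in $\w$. We claim that
$\pi[\w,\w_1]=0$. Otherwise (F1), applied to the equivariant map
$\w\to\Hom(\w_1,\U)$, provides $w\in\w$ of large weight $\mu$ and $w_1\in\w_1$ of
some weight $\alpha$ with $\pi[w,w_1]\neq0$. Neither $\alpha$ nor $\alpha+\mu$ is
large, so both are non--zero. Then $w$ and $w_1$ lie in $\fe$, contradicting
(\ref{zero}).

Now write $e\in\fe$ as $e=w+c$ with $w\in\w$ and $c\in\fc$. The map
$\pi\circ\ad c:\w\to\U$ is $\s$--equivariant, so it vanishes on all isotypic
components other than $\w_1$. On $\w_1$ it agrees with $\pi\circ\ad e$ by the
claim. It preserves weights, hence by (\ref{zero}) it annihilates all vectors of
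non--zero weight in $\w_1$. These vectors generate $\w_1$ under $\s$, so
$\pi[c,\w]=0$. Since $[c,\w]$ has no trivial constituents, we conclude
$[c,\w]\subset\w$.
\end{Proof}

\begin{Proposition}[Non--Vanishing of the Kernel]\label{nonzero}
The admissible subalgebra of Proposition \ref{constr} has non--zero kernel.
\end{Proposition}

\begin{Proof}
From $\h_{j+1}\subset\fa$ we get $\s_{j+3}\subset\fa_2\subset\fa_1$. By Lemma
\ref{block} the ideal of $\fa_1$ generated by $\s_{j+3}$ is a block $\s^*=\s(W)$.
It is contained in the ideal $\s$ of $\fa$. Because $E\subset D$, it acts
trivially on $Q$, and so $\E\subset\Hom(Q,\q_0/\fd_1)$ is a small representation
of $\s^*$. We write $\E=\E^0\oplus\E^+$ for its splitting into fixed vectors and
copies of $W$. Both summands are $G_1$--invariant, and they are orthogonal for the
scalar product of Lemma \ref{orbit}.

The block $\s^*\subset\h_j$ is a proper block of $\s_r\not\subset\h_{r+3}$. So $\s_r$
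contains a copy of $W$, whose action is a non--zero $\s^*$--equivariant map
$W\otimes_\R V\to V$. By (F2) some irreducible constituent of $V$ does not occur in
$W\otimes_\R W$. In particular it is non--trivial and lies in
$D\cong\fd_1/\fa_1$. Choose a copy $N\subset\fd_1$ of this constituent. By
equivariance $N$ acts trivially on $Q$, and its elements map $\E^0$ to $\E^+$ and
$\E^+$ to $\E^0$. We show that $N\subset\n$.

Let $\Psi=\Psi^0+\Psi^+$ be a point of $G_1\Phi$ and $y\in N$. The length of the
$\E^0$--component is constant on this orbit, which contains the curve
$s\mapsto e^{sy}\Psi$ by Lemma \ref{orbit}. Differentiating its square twice we
obtain
\[
 |\,y\,\Psi^+|\;=\;|\,y\,\Psi^0|\qquad\textrm{for all }y\in N .
\]
The map $y\mapsto y\Psi^0$ is $\s^*$--equivariant, hence zero or injective. If it
is injective, then so is $N\to\E^0$, $y\mapsto y\Psi^+$. The latter map is
equivariant under the stabilizer of $\Psi$ in $\s^*$, which must therefore act
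trivially on $N$. This is impossible: the stabilizer contains a conjugate of
$\s_{j+3}\subset\fd_2$, and the simple Lie algebra $\s^*$ acts faithfully on $N$.
Thus $y\Psi=0$ for all $y\in N$ and all $\Psi\in G_1\Phi$.
\end{Proof}

\begin{Theorem}[Existence of Killing Fields]\label{main}
There is a universal constant $C$ with the following property. Let $M$ be a
complete Riemannian manifold of dimension $n\geq2$ on which each $\nabla^iR$ is
bounded. If $M$ is curvature homogeneous up to order $k\geq C\log n$, then there is
a non--zero Killing generator in every frame. In particular $M$ has non--zero local
Killing fields near every point of a dense open subset. If moreover $M$ is
analytic, then the isometry group of its universal cover has positive dimension.
\end{Theorem}

\begin{Proof}
We may assume that $M$ is simply connected. Lemmas \ref{slow} and \ref{easy} and
Proposition \ref{nonzero} provide an admissible subalgebra with $\n\neq0$. By
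Proposition \ref{killing} either $\ff$ or $\n$ is a non--zero space of Killing
generators in all frames of $P$, and $P$ projects onto $M$. The remaining
statements follow from Nomizu's results recalled in Section \ref{filt}.
\end{Proof}

\section{Rigidity of Closed Manifolds}\label{closed}

In order to pass from one Killing field to homogeneity we apply Theorem
\ref{main} to the factors of the universal cover. This is possible without any
loss in the order:

\begin{Lemma}[Factors of the Universal Cover]\label{factor}
Let $M$ be closed, analytic and curvature homogeneous up to order $k\geq C\log n$.
Every factor $N$ of positive dimension in a Riemannian product decomposition of
the universal cover $\tilde M$ is curvature homogeneous up to order $k$ and has a
non--zero Killing field.
\end{Lemma}

\begin{Proof}
By Weyl's invariant theory the complete contractions of tensor products of
$R,\ldots,\nabla^kR$ separate the orbits of the orthogonal group. So curvature
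homogeneity up to order $k$ means that they are all constant. It suffices to
consider contractions with a connected contraction pattern. On a product such a
contraction is the sum of the corresponding functions on the factors, so it is
constant only if these are. Moreover $N$ is complete, simply connected and
analytic, and each $\nabla^iR$ is bounded on $N$. Either $N=\R$ or Theorem
\ref{main} applies.
\end{Proof}

For simply connected manifolds we use the additional information that the
Killing generators of Proposition \ref{killing} are the same in all frames of $P$.

\begin{Proposition}[Killing Fields with Zeros]\label{zeros}
Let $M$ be closed, simply connected, analytic and curvature homogeneous up to
order $k\geq C\log n$. If every Killing field of $M$ has a zero, then $M$ is
homogeneous.
\end{Proposition}

\begin{Proof}
The assumptions pass to de Rham factors, so we may assume that $M$ is
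irreducible. Every abelian Lie algebra of Killing fields has a common zero,
namely a zero of a topological generator of a torus of isometries containing
it. Lifted Killing fields commute with all constant vector fields $z$, which
gives
\begin{equation}\label{evs}
 z\,(\ev\,\xi)\;=\;-[\,z,\ev\,\xi\,],
 \qquad\qquad
 \ev_u[\xi,\xi']\;=\;-[\,\ev_u\xi,\ev_u\xi'\,].
\end{equation}
Choose an admissible subalgebra with $\n\neq0$ and suppose first that $\ff=0$. For
$u\in P^\circ$ the image of $\ev_u$ lies in $\q_1$ and contains $\n$. The elements
$y\in\n$ act nilpotently on $\q_1$, so they correspond to central elements of
the compact Lie algebra of Killing fields. Taking $u$ over a common zero of the
center we find $\n\subset\so\,V$. Then $y$ is both skew symmetric and nilpotent on
$V$. This contradicts $\n\neq0$.

Hence $\ff\neq0$. By (\ref{ideal}) and equivariance $[T_uP,\ff]\subset\ff$ for all
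$u\in P$. So (\ref{evs}) shows that there is a Lie algebra $\fk$ of Killing
fields with $\ev_u\fk=\ff$ for all $u\in P$. The center of $\fk$ has a common zero.
Thus the center of $\ff$ lies in $\so\,V$, so the center of $\fk$ vanishes
everywhere, and $\fk$ is compact semisimple. All its isotropy algebras are
isomorphic to $\ff\cap\so\,V$. They have maximal rank, because a maximal abelian
subalgebra has a common zero, and all orbits have the same positive dimension.

Let $I$ be the identity component of the isotropy group of a point $p$, with Lie
algebra $\mathfrak{i}$. By the slice theorem $I$ acts trivially on the normal
space of the orbit, whereas the tangent space $\mathfrak{i}^\perp\subset\fk$ is a
sum of non--trivial and pairwise inequivalent irreducible representations. So the
component $\Sigma\ni p$ of the fixed point set of $I$ is a totally geodesic
integral manifold of the normal distribution of the orbits. For $q\in\Sigma$ the
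quadratic form $\xi\mapsto|\xi(q)|^2$ is a multiple of the Killing form on each
irreducible summand of $\mathfrak{i}^\perp$, and the summands are orthogonal. The
factors belong to a finite set, since they are eigenvalues of the fixed form
$X\oplus x\mapsto|x|^2$ on $\ff$ relative to the Killing form of $\ff$. Hence they
are constant on $\Sigma$, and the orbits are totally geodesic. Two complementary
orthogonal totally geodesic distributions are parallel. As $M$ is irreducible,
there is only one orbit.
\end{Proof}

\begin{Theorem}[Rigidity of Closed Manifolds]\label{rigid}
Let $M$ be a closed Riemannian manifold of dimension $n\geq2$, which is curvature
homogeneous up to order $k\geq C\log n$.
\begin{enumerate}
\item If $M$ is Ricci flat, then it is flat.
\item If $M$ is K\"ahler--Einstein, then it is locally homogeneous. For
 non--positive scalar curvature it is locally symmetric.
\item If $M$ is analytic and has non--positive sectional curvature, then it is
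 locally symmetric.
\item If $M$ is analytic and aspherical with word hyperbolic fundamental group,
 then it is locally symmetric.
\item Let $M$ be analytic and simply connected. If $\chi(M)\neq0$, or $M$ is
 K\"ahler, or $M$ has even dimension and positive sectional curvature, then $M$
 is homogeneous.
\end{enumerate}
\end{Theorem}

\begin{Proof}
Einstein metrics are analytic by the theorem of DeTurck and Kazdan
\cite[Chapter 5]{bess}, so Lemma \ref{factor} applies in all cases.

In the situation of 5.\ every Killing field has a zero. This follows from the
Poincar\'e--Hopf Theorem, from the existence of a Hamiltonian function, and from
Berger's Theorem \cite{berg} respectively. Hence Proposition \ref{zeros} applies.

In 1.\ the Cheeger--Gromoll Splitting Theorem gives $\tilde M=\R^l\times N$ with $N$
closed, simply connected and Ricci flat \cite[Chapter 6]{bess}. By Bochner's
Theorem all Killing fields of $N$ are parallel and thus vanish. So $N$ is a point.

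In 2.\ the case of zero scalar curvature is covered by 1., and the positive case
by 5.\ applied to the compact universal cover. In the negative case the
canonical bundle is ample. By the theorem of Nadel and Frankel \cite{nade,fran}
a finite cover of $M$ is then biholomorphic to $M_1\times M_2$, where $M_1$ is
locally hermitian symmetric and the holomorphic automorphism group of $\tilde M_2$
is discrete. By uniqueness the K\"ahler--Einstein metric is a product and locally
symmetric on $M_1$. The Killing fields of $\tilde M_2$ are holomorphic, because
each de Rham factor has non--zero Ricci curvature and so has only one parallel
complex structure up to sign. By Lemma \ref{factor} the factor $M_2$ is a point.

In 3.\ we use Eberlein's result \cite[Section 4]{eber} that the universal cover of
a closed non--positively curved manifold is the product of a euclidean space, a
symmetric space of non--compact type and a factor with discrete isometry group.
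Again the last factor is a point.

Finally Farb and Weinberger \cite{fw} proved that a closed aspherical Riemannian
manifold of dimension at least two with word hyperbolic fundamental group is
locally symmetric, if this group has infinite index in the isometry group of
$\tilde M$. Together with Theorem \ref{main} this gives 4.
\end{Proof}

\end{document}
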